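\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]

\def\dd{\mathrm{d}}
\def\Rr{\mathbb{R}}
\def\BBB{\mathcal{B}}
\def\DDD{\mathcal{D}}
\def\JJJ{\mathcal{J}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The discrepancy of almost all spherical caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $N$ points on the two-dimensional sphere have a bounded number
of points in each cap of radius $N^{-1/2}$. We show that the discrepancy
exceeds $N^{1/4-\varepsilon}$ for all caps outside a set whose measure tends
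to zero. Thus the sharp exponent of Beck's mean square bound holds for almost
every individual cap. The same is true for the real projective plane and for
discs in the Euclidean plane.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec1}

Let $Q$ be the sphere $S^2$ or the projective plane $\Rr P^2$. These are the
compact symmetric spaces of rank one and dimension two. We normalize the
geodesic metric $\theta$ so that $Q$ has diameter $\pi$, and denote by $\mu$
the invariant probability measure. Let $\BBB(y,r)$ be the open ball with
center $y$ and radius $r$, and let $v(r)$ be its measure. The balls in $S^2$
are the spherical caps.

The local discrepancy of an $N$-point set $\DDD_N\subset Q$ is
\begin{equation}
\Lambda(y,r)=\#\{\BBB(y,r)\cap\DDD_N\}-Nv(r).
\label{eq1.1}
\end{equation}
We regard it as a random variable with respect to the probability measure
\[
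\dd\PP=\tfrac12\sin r\,\dd r\,\dd\mu(y),\qquad y\in Q,\quad 0\le r\le\pi,
\]
and write $\EE$ for the expectation.

The second moment of $\Lambda$ is well understood. On $S^2$, Stolarsky's
invariance principle \cite{St} reads
\begin{equation}
4\,\EE\Lambda^2+\tau[\DDD_N]=\tfrac23N^2,\qquad
\tau[\DDD_N]=\sum\nolimits_{x_1,x_2\in\DDD_N}\sin\tfrac12\theta(x_1,x_2).
\label{eq1.2}
\end{equation}
Beck \cite{Be1} proved that every $N$-point set satisfies
\begin{equation}
(\EE\Lambda^2)^{1/2}\gtrsim N^{1/4}.
\label{eq1.3}
\end{equation}
This order is attained by a suitable choice of one point in each cell of a
partition of $S^2$ into $N$ cells of equal area and diameter $O(N^{-1/2})$,
see \cite{Al1,St}. Skriganov extended the identity \eqref{eq1.2} and the
sharp mean square bounds to all projective spaces \cite{Sk1,Sk2}. For upper
bounds on other moments see \cite{BCCGT}.

A lower bound for a moment gives no information about a typical cap, since
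the moment may be carried by a few exceptional caps. This does happen for
half-planes. Their mean square discrepancy obeys the same bound
\eqref{eq1.3}, see \cite{Al2}, while for a slightly modified square lattice
their mean discrepancy is only $O(\log^2N)$, see \cite{BC}.

In this paper we show that caps behave in the opposite way. We make one
assumption on the points, which excludes large clusters.

\begin{definition}\label{def1.1}
A set $\DDD_N\subset Q$ has \emph{multiplicity at most $A$} if every ball of
radius $N^{-1/2}$ contains at most $A$ of its points.
\end{definition}

Sets with separation $\gtrsim N^{-1/2}$ have bounded multiplicity. These
include best packings and minimizers of the Coulomb energy \cite{Da}. The
sets obtained from partitions as above also have bounded multiplicity.
Our main result is the following.

\begin{theorem}\label{thm1.1}
Let $Q=S^2$ or $\Rr P^2$, $A\ge1$ and $\varepsilon>0$. For every $N\ge2$ and
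every set $\DDD_N\subset Q$ of multiplicity at most $A$, we have
\begin{equation}
\PP\{\,|\Lambda|\le N^{1/4-\varepsilon}\,\}\le
C(A,\varepsilon)\,(\log N)^{-1/80}.
\label{eq1.4}
\end{equation}
\end{theorem}

In particular, $(\EE|\Lambda|^p)^{1/p}\ge N^{1/4-o(1)}$ for such sets and
every fixed $p>0$, even if the integration is restricted to an arbitrary
family of balls whose measure is bounded away from zero.

The exponent $1/4$ in \eqref{eq1.4} is sharp. Indeed, Theorem~\ref{thm1.1},
the identity \eqref{eq1.2} and Chebyshev's inequality give the following.

\begin{corollary}\label{cor1.1}
Let $\DDD_N\subset S^2$ be sets of uniformly bounded multiplicity with
$\frac23N^2-\tau[\DDD_N]\le N^{1/2+o(1)}$. Then
\[
\frac{\log|\Lambda|}{\log N}\longrightarrow\frac14
\quad\text{in probability as }N\to\infty .
\]
\end{corollary}

Theorem~\ref{thm1.1} is deduced from a statement on discs in the plane, in
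which the main term is almost arbitrary. We write $z=(x,r)\in\Rr^2\times\Rr$
and put
\[
\Omega=\{|x|\le1,\ \tfrac14\le r\le1\},\qquad
\Omega^*=\{|x|\le2,\ \tfrac18\le r\le2\}.
\]
The Lebesgue measure of a set $E$ is denoted by $|E|$.

\begin{theorem}\label{thm1.2}
Let $R\ge2$, $A\ge1$ and $\varepsilon>0$. Let $P\subset\Rr^2$ have at most
$A$ points in every disc of radius $1/R$. Let $V$ be a real function on
$\Omega^*$ with $\|V\|_{C^2}\le A$ and $\partial_rV\ge1/A$, and put
\begin{equation}
n(x,r)=\#\{p\in P:|p-x|<r\},\qquad D=n-R^2V.
\label{eq1.5}
\end{equation}
Then
\begin{equation}
|\{z\in\Omega:|D(z)|\le R^{1/2-\varepsilon}\}|\le
C(A,\varepsilon)\,(\log R)^{-1/80}.
\label{eq1.6}
\end{equation}
\end{theorem}

Take $V=\pi r^2$ and dilate by $R$. The theorem then says that for \emph{any}
uniformly discrete planar set the error in the circle problem exceeds
$R^{1/2-\varepsilon}$ for almost all discs with centers in $|x|\le R$ and
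radii in $[R/4,R]$.

Results on typical values were known in other settings. For the integer
lattice, the limit distribution of the error was obtained by Heath-Brown
\cite{HB} and by Bleher, Cheng, Dyson and Lebowitz \cite{BCDL}, using
summation formulas and the linear independence of square roots. For
axis-parallel rectangles and arbitrary point sets, Hinrichs \cite{Hi} has
recently shown that the discrepancy is $\gtrsim\sqrt{\log N}$ on a set of
measure bounded below. We know of no earlier result of this kind for caps or
discs and point sets without arithmetic or random structure.

Our results have limits that should be stated. We have not removed the
assumption on multiplicity, and we treat only dimension two. Nor do we close
the gap between \eqref{eq1.3} and Beck's upper bound $N^{1/4}\sqrt{\log N}$
for the least maximal discrepancy, see \cite{Be2} and the discussion in
\cite{BEGLM}.

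The proof runs as follows. If the radius is treated as time, the part of $D$
at a frequency $\lambda$ slightly above $R$ is a solution of the wave
equation. The theorems of Guth, Wang and Zhang \cite{GWZ} bound such
solutions in $L_4$ with a loss $\lambda^{\eta}$. This loss is too large for
our purpose, since it allows the wave to live on a set of measure tending to
zero. We remove it by using the fact that a discrete set radiates in all
directions. The same estimate shows that the energy of the wave is evenly
spread down to a large constant number of wavelengths. On the other hand, if
$D$ is small on a large set, then for most $\lambda$ the wave is small near
that set.

Besides the theorems of \cite{GWZ}, we borrow the splitting of a square
function into high and low frequencies from \cite{GSW,GWZ}, and induction on
scales with a large fixed step from \cite{BG}.

Section~\ref{sec2} contains the estimates for the wave
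(Proposition~\ref{prop2.1}). Theorem~\ref{thm1.2} is proved in
Section~\ref{sec3}, and Theorem~\ref{thm1.1} in Section~\ref{sec4}.

\section{The wave generated by a point set}\label{sec2}

In this section and the next we keep the assumptions of
Theorem~\ref{thm1.2}. We may assume that $\varepsilon\le1/8$ and that $R$ is
large. We may also assume that $P$ lies in the disc $|p|\le4$, so that
$\#P\lesssim R^2$. Implied constants may depend on $A$ and $\varepsilon$.
We write $e(s)=e^{2\pi is}$, and call the support of the Fourier transform of
a function its spectrum.

For $P'\subset P$, $T\ge R$ and any disc $B$ of radius $T$, we have the large
sieve inequality
\begin{equation}
\int_B\Big|\sum\nolimits_{p\in P'}e(-p\cdot\xi)\Big|^2\dd\xi
\lesssim T^2\,\#P'.
\label{eq2.1}
\end{equation}
To see this, majorize the indicator of $B$ by a function with integral
$O(T^2)$ and spectrum in the disc $|x|\le1/T$, and expand the square.

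Let
\begin{equation}
R^{1+\varepsilon}\le\lambda\le R^{1+2\varepsilon},\qquad K=\lambda/R,
\label{eq2.2}
\end{equation}
so that $R^\varepsilon\le K\le R^{1/4}$. Fix a nonzero function
$0\le a\in C_0^\infty(1,2)$, and a Schwartz function $\chi$ on $\Rr$ with
spectrum in $[-1,1]$ and $|\chi|\ge1$ on $[0,2]$. Put
\begin{equation}
\begin{gathered}
k(x,t)=\int_{\Rr^2}a(|\xi|/\lambda)\,e(x\cdot\xi+t|\xi|)\,\dd\xi,\\
u(x,t)=\frac1{R\lambda}\sum_{p\in P}k(x-p,t),\qquad U(x,t)=\chi(t)u(x,t).
\end{gathered}
\label{eq2.3}
\end{equation}
The spectrum of $U$ lies in the set $\lambda\le|\xi|\le2\lambda$,
$|\tau-|\xi||\le1$. By \eqref{eq2.1}, $\|U\|_2\lesssim1$.

Fix also an even Schwartz function $\psi\ge0$ on $\Rr^3$ that has integral
$1$, is positive for $|z|\le2$, and has spectrum in the unit ball. We write
$\psi_s(z)=s^3\psi(sz)$.

\begin{proposition}\label{prop2.1}
We have $\|U\|_4\lesssim1$. Moreover, there is an absolute integer $M\ge100$
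such that
\begin{equation}
\big\|\,|U|^2*(\psi_{\delta\lambda}-\psi_{\delta^{-3}})\big\|_2
\lesssim\delta^{1/2}
\label{eq2.4}
\end{equation}
whenever $\delta=M^{-j}\ge K^{-1/2}$ with an integer $j\ge1$.
\end{proposition}

We decompose $U$ according to directions. The integer $M$ is chosen in
Lemma~\ref{lem2.4}, and the constants in Lemmas~\ref{lem2.2} and
\ref{lem2.3} may depend on it. We use the scales $\delta_j=M^{-j}$,
$1\le j\le j_*$, where $j_*$ is the least integer with
$\delta_{j_*}\le K^{-4/3}$. Each of these scales $\delta$ satisfies
\begin{equation}
\delta^2\ge1/R,\qquad \lambda\delta^2\ge R^{1/4}.
\label{eq2.5}
\end{equation}

Take $0\le\beta\in C_0^\infty(-1,1)$ whose integer translates sum to one. The
functions $\beta(\alpha/(2\pi\delta)-i)$, $i\bmod\delta^{-1}$, form a
partition of unity on the circle of angles $\alpha$. They are supported on
arcs $J$ of length $4\pi\delta$, which we call $\delta$-arcs, and we denote
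them by $\beta_J$. Inserting $\beta_J(\arg\xi)$ in the integral
\eqref{eq2.3} defines $k_J$, $u_J$ and $U_J$. We put
$\omega(\alpha)=(\cos\alpha,\sin\alpha)$, and write $\omega_J$ for this vector
at the midpoint of $J$. By \eqref{eq2.1}, $\sum_J\|U_J\|_2^2\lesssim1$.
We shall estimate
\[
B(\delta)=\sum\nolimits_J\|U_J\|_{L_4(\Rr^3)}^4 .
\]

We need two results of Guth, Wang and Zhang, valid for every $\eta>0$.

\emph{Local smoothing} \cite[Theorem~1.2]{GWZ}. If $f$ has spectrum in
$\lambda\le|\xi|\le2\lambda$, then
\begin{equation}
\big\|\chi(t)\,e^{it\sqrt{-\Delta}}f\big\|_{L_4(\Rr^3)}^4\le
C_\eta\lambda^\eta\|f\|_{L_4(\Rr^2)}^4 .
\label{eq2.6}
\end{equation}
In \cite{GWZ} the time interval is $[1,2]$. The form \eqref{eq2.6} follows by
rescaling and summing over dyadic intervals, the range $|t|\le1/\lambda$
being trivial.

\emph{The square function estimate} \cite[Theorem~1.1]{GWZ}. Let
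$\delta\le M^{-2}$, and let $\JJJ$ be the family of $\delta$-arcs meeting a
given $M\delta$-arc. If each $F_J$ has spectrum in the set
$\lambda\le|\xi|\le2\lambda$, $\arg\xi\in J$,
$|\tau-|\xi||\le\lambda\delta^2$, then
\begin{equation}
\Big\|\sum\nolimits_{J\in\JJJ}F_J\Big\|_4^4\le
C_\eta M^\eta\Big\|\sum\nolimits_{J\in\JJJ}|F_J|^2\Big\|_2^2 .
\label{eq2.7}
\end{equation}
This is the usual Lorentz-rescaled form of that theorem. If the
$M\delta$-arc is centered at $0$, the linear map
\[
(\xi,\tau)\mapsto\lambda^{-1}\big(\tau+\xi_1,\ (M\delta)^{-1}\xi_2,\
(M\delta)^{-2}(\tau-\xi_1)\big)
\]
takes the spectra to sectors of aperture $\simeq1/M$ in the
$O(M^{-2})$-neighborhood of a fixed compact part of the cone $X_1X_3=X_2^2$.

The first lemma supplies orthogonality. For
$\kappa=(\zeta,\tau)\in\Rr^2\times\Rr$ put
\[
q_\kappa(\alpha)=\tau-\zeta\cdot\omega(\alpha).
\]

\begin{lemma}\label{lem2.1}
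\textup{(i)} If $\kappa$ lies in the spectrum of $U_J\overline{U_{J'}}$, then
$|q_\kappa|\le2$ at some point of any arc containing $J\cup J'$.

\textup{(ii)} Let $I$ be an arc of length $|I|\le\pi$, and let
$H=\max_I|q_\kappa|$. Then, with absolute constants,
$|q_\kappa'|\lesssim H/|I|$ and $|q_\kappa''|\lesssim H/|I|^2$ on $I$. The set
$\{\alpha\in I:|q_\kappa(\alpha)|\le2\}$ consists of at most three arcs of
total length $O(|I|H^{-1/2})$.
\end{lemma}

\begin{proof}
(i) We have $\zeta=\xi-\xi'$ and $|\tau-|\xi|+|\xi'||\le2$, where
$\alpha_1=\arg\xi\in J$ and $\alpha_2=\arg\xi'\in J'$. Hence $q_\kappa$
differs by at most $2$ from the function
\[
|\xi|(1-\cos(\alpha-\alpha_1))-|\xi'|(1-\cos(\alpha-\alpha_2)).
\]
This function is nonpositive at $\alpha_1$ and nonnegative at $\alpha_2$.

(ii) Center $I$ at $0$. Then $q_\kappa(\alpha)/\cos^2(\alpha/2)$ is a
quadratic polynomial in $\tan(\alpha/2)$. The estimates follow from the
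Markov and Remez inequalities for this polynomial. A nonconstant $q_\kappa$
takes each value at most twice, which bounds the number of arcs.
\end{proof}

The second lemma says that a narrow sector carries little energy.

\begin{lemma}\label{lem2.2}
Let $J$ be a $\delta$-arc, and let $T\subset\Rr^2$ be a rectangle with side
$\delta^2$ along $\omega_J$ and side $\delta$ along $\omega_J^\perp$. Then,
for all $t$,
\begin{equation}
\frac1{|T|}\int_T|U_J(x,t)|^2\dd x\lesssim\delta+K^{-1}.
\label{eq2.8}
\end{equation}
\end{lemma}

\begin{proof}
Use the coordinates given by $\omega_J,\omega_J^\perp$, and substitute
$\xi=\lambda(\eta_1,\delta\eta_2)$ in the integral for $k_J$. The phase
becomes $\lambda\delta^2(X\cdot\eta+t\,h(\eta))$, where
\[
X=\Big(\frac{x_1+t}{\delta^2},\frac{x_2}\delta\Big),\qquad
h(\eta)=\frac{(\eta_1^2+\delta^2\eta_2^2)^{1/2}-\eta_1}{\delta^2}.
\]
The amplitude and $h$ have derivatives bounded uniformly in $\delta$.
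By \eqref{eq2.5}, integration by parts gives $|k_J|\lesssim R^{-10}$ for
$|X|\ge C(1+|t|)$.

Thus, up to an error $O(R^{-10})$, the function $u_J(\cdot,t)$ on $T$ depends
only on the set $P'$ of points in a rectangle whose sides are $O(1+|t|)$
times those of $T$. Since $\delta^2\ge1/R$, we have
$\#P'\lesssim(1+|t|)^2R^2|T|$.

Put $T_1=\lambda\delta+R$. The spectrum of $k_J(\cdot,t)$ is covered by
$O(\lambda/T_1)$ discs of radius $T_1$. By Plancherel's theorem and
\eqref{eq2.1}, the contribution of $P'$ has squared $L_2(\Rr^2)$-norm
\[
\lesssim(R\lambda)^{-2}\lambda T_1\,\#P'
\lesssim(1+|t|)^2(\delta+K^{-1})|T|.
\]
Multiplying by $|\chi(t)|^2$, we obtain \eqref{eq2.8}.
\end{proof}

At the finest scale there is a saving of a power of $K$.

\begin{lemma}\label{lem2.3}
We have $B(\delta_{j_*})\lesssim K^{-2/3+1/30}$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_{j_*}\simeq K^{-4/3}$ and
$\ell=R/(\lambda\delta)\simeq K^{1/3}$. Put
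\[
W_J(x)=(1+\lambda|x\cdot\omega_J|+\lambda\delta|x\cdot\omega_J^\perp|)^{-10},
\qquad S_J(x)=\sum\nolimits_pW_J(x-p).
\]
Since $|k_J(x,0)|\lesssim\lambda^2\delta\,W_J(x)$, we have
$|u_J(x,0)|\lesssim\ell^{-1}S_J(x)$. The assumption on $P$ gives
$S_J\lesssim\ell$, and also $S_J^2\le CS_J+S_J'$, where
\[
S_J'(x)=\sum\nolimits_{|p-p'|>1/R}W_J(x-p)W_J(x-p').
\]
Considering separately the cases $S_J\le2C$ and $S_J>2C$, we find
\begin{equation}
S_J^4\lesssim S_J+\ell^2S_J'.
\label{eq2.9}
\end{equation}

There are $\delta^{-1}$ arcs, so
$\sum_J\int S_J\lesssim\delta^{-1}R^2(\lambda^2\delta)^{-1}=\ell^2$.
Next, $W_J*W_J\lesssim(\lambda^2\delta)^{-1}W_J$, and
\begin{align*}
\sum\nolimits_JW_J(x)
&\le(1+\lambda\delta|x|)^{-8}
\sum\nolimits_J(1+\lambda|x\cdot\omega_J|)^{-2}\\
&\lesssim(\lambda\delta|x|)^{-1}(1+\lambda\delta|x|)^{-7}.
\end{align*}
For fixed $p$, the sum of the last expression over $x=p-p'$ with $|x|>1/R$ is
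$O(R^2(\lambda\delta)^{-2})=O(\ell^2)$. Hence
\[
\sum\nolimits_J\int S_J'\lesssim(\lambda^2\delta)^{-1}R^2\ell^2=\delta\ell^4.
\]
By \eqref{eq2.9},
\[
\sum\nolimits_J\|u_J(\cdot,0)\|_4^4\lesssim\ell^{-2}+\delta\ell^2
\lesssim K^{-2/3}.
\]
Since $K\ge R^\varepsilon$, we can choose $\eta=\eta(\varepsilon)$ with
$\lambda^\eta\le K^{1/30}$. Applying \eqref{eq2.6} to each $u_J(\cdot,0)$
finishes the proof.
\end{proof}

\begin{lemma}\label{lem2.4}
If $M$ is a sufficiently large absolute constant, then
\begin{equation}
B(\delta_{j-1})\le M^{1/10}B(\delta_j)+O(\delta_j+K^{-1}),
\qquad 2\le j\le j_*.
\label{eq2.10}
\end{equation}
\end{lemma}

\begin{proof}
Write $\delta=\delta_j$. Let $I$ be an $M\delta$-arc, $\JJJ$ the family of
$\delta$-arcs meeting $I$, and $I^*$ their union. The function $U_I$ is
obtained from $\sum_{J\in\JJJ}U_J$ by convolution in $x$ with a kernel whose
$L_1$-norm is bounded by an absolute constant. Therefore \eqref{eq2.7} gives
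\begin{equation}
\|U_I\|_4^4\le CM^{1/20}\int_{\Rr^3}
\Big|\sum\nolimits_{J\in\JJJ}\widehat{|U_J|^2}(\kappa)\Big|^2\dd\kappa
\label{eq2.11}
\end{equation}
with an absolute constant $C$.

Suppose first that $\max_{I^*}|q_\kappa|\ge M^2$. By Lemma~\ref{lem2.1}(ii),
the subset of $I^*$ where $|q_\kappa|\le2$ consists of at most three arcs of
length $O(\delta)$. By Lemma~\ref{lem2.1}(i), the number of nonzero terms in
the sum is bounded by an absolute constant. So these $\kappa$ contribute at
most $C\sum_{J\in\JJJ}\|U_J\|_4^4$ to the integral, again with an absolute
constant.

For the other $\kappa=(\zeta,\tau)$, the bounds for $q_\kappa''$ and
$q_\kappa'$ in Lemma~\ref{lem2.1}(ii) give
\[
|\zeta\cdot\omega_J|\le C\delta^{-2},\qquad
|\zeta\cdot\omega_J^\perp|\le CM\delta^{-1},\qquad J\in\JJJ .
\]
Let $\varphi_J$ be a rescaled Schwartz function on $\Rr^2$ whose Fourier
transform equals $1$ on this rectangle. By the Cauchy--Schwarz inequality,
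these $\kappa$ contribute at most
\[
CM\sum\nolimits_{J\in\JJJ}\big\|\,|U_J|^2*_x\varphi_J\big\|_2^2 .
\]
The function $|U_J|^2*_x\varphi_J$ has $L_1$-norm $O(\|U_J\|_2^2)$. By
Lemma~\ref{lem2.2}, its $L_\infty$-norm is at most $C_M(\delta+K^{-1})$.

We now sum \eqref{eq2.11} over $I$. Each $J$ occurs a bounded number of
times, and $\sum_J\|U_J\|_2^2\lesssim1$. Thus
\[
B(M\delta)\le CM^{1/20}B(\delta)+C_M'(\delta+K^{-1}),
\]
where $C$ is absolute. It remains to take $M\ge C^{20}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop2.1}]
We iterate \eqref{eq2.10} and apply Lemma~\ref{lem2.3}. Since
$M^{j_*/10}\lesssim K^{2/15}$ and
$\frac2{15}-\frac23+\frac1{30}=-\frac12$, we obtain
\begin{equation}
B(\delta_j)\lesssim K^{-1/2}+
\sum_{j<i\le j_*}M^{(i-j)/10}(\delta_i+K^{-1})
\lesssim\delta_j+K^{-1/2}.
\label{eq2.12}
\end{equation}
For $j=1$ there are only $M$ arcs, and hence $\|U\|_4\lesssim1$.

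Now let $\delta=\delta_j\ge K^{-1/2}$, so that $\delta^{-3}\le\delta\lambda$.
The Fourier transform of $\psi_{\delta\lambda}-\psi_{\delta^{-3}}$ is bounded
and vanishes for $|\kappa|>\delta\lambda$. It is $O(\delta)$ for
$|\kappa|\le\delta^{-2}$, so these frequencies contribute
$O(\delta^2\|U\|_4^4)=O(\delta^2)$ to the square of the norm in
\eqref{eq2.4}.

Let $\delta^{-2}\le|\kappa|\le\delta\lambda$. In the sum
\[
\widehat{|U|^2}(\kappa)=
\sum\nolimits_{J,J'}\widehat{U_J\overline{U_{J'}}}(\kappa)
\]
only arcs $J,J'$ at distance $O(\delta)$ contribute. On every half-circle we
have $\max|q_\kappa|\gtrsim|\kappa|\ge\delta^{-2}$. By Lemma~\ref{lem2.1},
only $O(1)$ terms of the sum are nonzero. These frequencies therefore
contribute $O(B(\delta))$, which is $O(\delta)$ by \eqref{eq2.12}.
\end{proof}

\section{Proof of Theorem 1.2}\label{sec3}

The natural size of the oscillation of $D$ at distance $1/\lambda$ is
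\[
\sigma=\sigma_\lambda=R\lambda^{-1/2}.
\]
By \eqref{eq2.2}, $R^{1/2-\varepsilon}\le\sigma\le R^{1/2}$. We need two more
lemmas.

\begin{lemma}\label{lem3.1}
There is a function $g:\Omega\to\Rr^3$ such that the remainder
\[
Z(z,y)=D(z+y/\lambda)-D(z)-y\cdot g(z)
\]
satisfies $\|Z(\cdot,y)\|_{L_2(\Omega)}\lesssim(1+|y|)^2\sigma$ for
$y\in\Rr^3$, $|y|\le\lambda/8$.
\end{lemma}

\begin{proof}
The Fourier transform of $n(\cdot,r)$ is $\sum_pe(-p\cdot\xi)$ times the
transform of the disc of radius $r$. For $\frac18\le r\le2$, the $i$-th
derivative of the latter in $r$ is $O((1+|\xi|)^{i-3/2})$. Write $n=n_0+n_1$,
where $n_0$ contains the spatial frequencies $|\xi|\le\lambda$. Applying
\eqref{eq2.1} on dyadic annuli, we obtain
\[
\|n_1\|_{L_2(\Omega^*)}^2\lesssim R^2/\lambda=\sigma^2,\qquad
\|\nabla^2_{x,r}n_0\|_{L_2(\Omega^*)}^2\lesssim R^2\lambda^3
=\lambda^4\sigma^2 .
\]
The second derivatives of $R^2V$ are $O(R^2)=O(\lambda^2\sigma)$. Taylor's
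formula gives the claim with $g=\lambda^{-1}\nabla(n_0-R^2V)$.
\end{proof}

The interaction between different points is measured by
\[
\Pi(\lambda)=R^{-2}\sum\nolimits_{p\ne p'}
\min\{\lambda|p-p'|,\ (\lambda|p-p'|)^{-3}\}.
\]

\begin{lemma}\label{lem3.2}
Let $F\subset\Omega$ be a measurable set on which $|D|\le R^{1/2}$, and let
$16\le s\le R^{1/4}$. Then
\begin{equation}
\int_F|U|^2*\psi_s\ge c\,|F|^2-Cs^5\big(\Pi(\lambda)+R^{-1}\big),
\label{eq3.1}
\end{equation}
where $c,C>0$ depend only on $A$.
\end{lemma}

\begin{proof}
Put $w=|\chi|^2(\mathbf 1_F*\psi_s)\ge0$. The transform
$\widehat w(\zeta,\tau)$ vanishes for $|\zeta|>s$, and its derivatives in
$\tau$ of order at most three are $O(1)$. The left side of \eqref{eq3.1}
equals $(R\lambda)^{-2}\sum_{p,p'}I(p,p')$, where
\begin{align*}
I(p,p')&=\int w(x,t)\,k(x-p,t)\,\overline{k(x-p',t)}\,\dd x\,\dd t\\
&=\int_{|\zeta|\le s}e(p'\cdot\zeta)
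\int b(\xi,\zeta)\,e(-(p-p')\cdot\xi)\,\dd\xi\,\dd\zeta
\end{align*}
and
\[
b(\xi,\zeta)=a(|\xi|/\lambda)\,a(|\xi+\zeta|/\lambda)\,
\widehat w(\zeta,|\xi+\zeta|-|\xi|).
\]
The derivatives of $b$ in $\xi$ of order $i\le3$ are $O((s/\lambda)^i)$.
Therefore
\[
|I(p,p')|\lesssim s^5\lambda^2(\lambda|p-p'|)^{-3},\qquad
|I(p,p')-I(p',p')|\lesssim s^2\lambda^3|p-p'|.
\]
Since $I(p',p')\ge0$, the terms with $p\ne p'$ contribute at least
$-Cs^5\Pi(\lambda)$.

In a diagonal term we replace $b$ by
$a(|\xi|/\lambda)^2\,\widehat w(\zeta,\zeta\cdot\xi/|\xi|)$, with an error
$O(s^2/\lambda)$. Put $c_a=\int a(\varrho)^2\varrho\,\dd\varrho$. Fourier
inversion gives
\begin{align}
\lambda^{-2}I(p,p)
&=c_a\int_0^{2\pi}\!\!\int_\Rr w(p-t\omega(\alpha),t)\,\dd t\,\dd\alpha
+O(s^4/\lambda)\notag\\
&\ge c_a\int_{\Rr^2}w(x,|x-p|)\frac{\dd x}{|x-p|}-O(s^4/\lambda).
\label{eq3.2}
\end{align}

Tile $\Rr^3$ by coordinate cubes $G$ of side $1/s$. There are $O(s^3)$ cubes
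meeting $\Omega$, and they lie in $\Omega^*$. On such a cube,
$w\gtrsim s^3|F\cap G|$. If $(x,r_1)$ and $(x,r_2)$ belong to $F\cap G$ and
$r_1<r_2$, then
\[
n(x,r_2)-n(x,r_1)\ge R^2(r_2-r_1)/A-2R^{1/2}.
\]
Taking the supremum over $r_1,r_2$ and integrating in $x$, we find
\[
R^{-2}\sum\nolimits_p|\{x:(x,|x-p|)\in G\}|\ge
|F\cap G|/A-2R^{-3/2}s^{-2}.
\]
By \eqref{eq3.2}, the diagonal terms contribute at least
$c\sum_Gs^3|F\cap G|^2-O(s^4/R)$. The Cauchy--Schwarz inequality now yields
\eqref{eq3.1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.2}]
Let $E$ be the set in \eqref{eq1.6}. Put $m=|E|$ and $L=\log R$. We may
assume that $m>0$.

\emph{Step 1. Choice of the frequency.} Put
\[
\Theta(\lambda)=\int_{\Omega^*}
\min\{|D|/\sigma_\lambda,\ \sigma_\lambda/|D|\}.
\]
Let $\lambda$ run over the powers of two satisfying \eqref{eq2.2}. There are
$\gtrsim L$ of them. Summing geometric progressions, we see that
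$\sum_\lambda\Theta(\lambda)\lesssim1$ and
\[
\sum\nolimits_\lambda\Pi(\lambda)\lesssim
R^{-2}\sum\nolimits_{p,p'}(1+R|p-p'|)^{-3}\lesssim1 .
\]
We can therefore fix $\lambda$ such that
\begin{equation}
\Theta(\lambda)+\Pi(\lambda)\lesssim L^{-1}.
\label{eq3.3}
\end{equation}
Note that $|D|\le\sigma$ on $E$.

\emph{Step 2. The discrepancy is small near a large part of $E$.}
For $z\in E$ let
\[
Y(z)=\{y\in\Rr^3:|y|\le2,\ z+y/\lambda\in E\}.
\]
Tile $\Rr^3$ by cubes of side $1/\lambda$, and remove from $E$ the cubes in
which its density is less than $c_1m$. For a small absolute $c_1>0$ this
removes measure at most $m/4$, and $|Y(z)|\ge c_1m$ at the remaining points.
By Lemma~\ref{lem3.1} and Chebyshev's inequality, we may remove a further set
of measure at most $m/4$ to ensure that
\[
\int_{|y|\le2}|Z(z,y)|^2\dd y\lesssim\sigma^2/m.
\]
Let $F$ be the set that is left, so that $|F|\ge m/2$.

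Let $z\in F$. A slab of width $d$ meets the ball $|y|\le2$ in volume $O(d)$.
Hence $|y\cdot g(z)|\gtrsim m|g(z)|$ on at least half of $Y(z)$. On the other
hand, $|y\cdot g(z)|\le2\sigma+|Z(z,y)|$ on $Y(z)$. Thus
\[
m^3|g(z)|^2\lesssim\int_{Y(z)}|y\cdot g(z)|^2\dd y\lesssim\sigma^2/m ,
\]
that is, $|g|\lesssim\sigma m^{-2}$ on $F$. Lemma~\ref{lem3.1} now gives
\[
\|D(\cdot+y/\lambda)\|_{L_2(F)}\lesssim m^{-2}(1+|y|)^2\sigma,
\qquad|y|\le\lambda/8.
\]

For $X\ge0$ we have $X\le\min\{X,1/X\}^{1/3}(1+X^2)^{2/3}$. We apply this
with $X=|D|/\sigma$. H\"older's inequality and \eqref{eq3.3} give
\begin{equation}
\sigma^{-1}\|D(\cdot+y/\lambda)\|_{L_1(F)}\lesssim
L^{-1/3}m^{-3}(1+|y|)^3,\qquad|y|\le\lambda/8.
\label{eq3.4}
\end{equation}

\emph{Step 3. The wave is small near $F$.} Put
$\phi(h)=\int\varrho^{1/2}a(\varrho)e(h\varrho)\,\dd\varrho$. This is a
Schwartz function all of whose moments vanish. In polar coordinates,
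\[
k(x,r)=2\pi\int_0^\infty a(\varrho/\lambda)\,e(r\varrho)\,
J_0(2\pi\varrho|x|)\,\varrho\,\dd\varrho .
\]
For $\frac18\le r\le2$ and $|x|\le6$ this gives
\[
k(x,r)=e(\tfrac18)\,r^{-1/2}\lambda^{3/2}\phi(\lambda(r-|x|))
+O\big(\lambda^{1/2}(1+\lambda|r-|x||)^{-2}\big).
\]
For $|x|\ge\frac1{16}$ this follows from the asymptotic expansion of the
Bessel function $J_0$. For smaller $|x|$ both $k$ and the main term decay
faster than any power of $\lambda$.

An annulus of width $1/R$ and bounded radius contains $O(R)$ points of $P$.
Summing over $P$, we therefore obtain
\begin{equation}
|U(x,r)|\lesssim\sigma^{-1}
\Big|\sum\nolimits_p\phi(\lambda(r-|x-p|))\Big|+\lambda^{-1/2},
\qquad(x,r)\in\Omega^*.
\label{eq3.5}
\end{equation}
Moreover,
\[
\sum\nolimits_p\phi(\lambda(r-|x-p|))=
\int_\Rr\phi'(h)\,n(x,r-h/\lambda)\,\dd h .
\]
Let $(x,r)$ lie within distance $\lambda^{-1/2}$ of $\Omega$. With an error
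$O(1)$, we may restrict the last integral to $|h|\le\lambda^{1/2}$ and then
replace $n$ by $D$. Indeed, the moments of $\phi'$ vanish, so $R^2V$
contributes $O(R^2\lambda^{-2})$. Now \eqref{eq3.4} and \eqref{eq3.5} give
\begin{equation}
\|U(\cdot+y/\lambda)\|_{L_1(F)}\lesssim L^{-1/3}m^{-3}(1+|y|)^3
\label{eq3.6}
\end{equation}
for $|y|\le\lambda^{1/2}$. For larger $|y|$ the bound \eqref{eq3.6} follows
from $\|U\|_2\lesssim1$.

By H\"older's inequality and the bound $\|U\|_4\lesssim1$ of
Proposition~\ref{prop2.1},
\[
\int_F|U(z+y/\lambda)|^2\dd z\le
\|U(\cdot+y/\lambda)\|_{L_1(F)}^{2/3}\|U\|_4^{4/3}
\lesssim L^{-2/9}m^{-2}(1+|y|)^2 .
\]
Integrating against $\psi_\delta(y)$, where $0<\delta\le1$, we get
\begin{equation}
\int_F|U|^2*\psi_{\delta\lambda}\lesssim L^{-2/9}m^{-2}\delta^{-2}.
\label{eq3.7}
\end{equation}

\emph{Step 4. Comparison of the two averages.} Choose
$\delta=M^{-j}\simeq L^{-1/20}$ and put $s=\delta^{-3}$. By \eqref{eq2.4},
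the left sides of \eqref{eq3.1} and \eqref{eq3.7} differ by
$O(\delta^{1/2})$. In view of \eqref{eq3.3}, it follows that
\[
m^2\lesssim\delta^{1/2}+\delta^{-15}L^{-1}+L^{-2/9}m^{-2}\delta^{-2}
\lesssim L^{-1/40}+m^{-2}L^{-1/10}.
\]
Hence $m\lesssim L^{-1/80}$, which is \eqref{eq1.6}.
\end{proof}

\section{Proof of Theorem 1.1}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{thm1.1} for the sphere]
We may assume that $N$ is large and $\varepsilon\le1/8$. Since
$\Lambda(y,r)=-\Lambda(-y,\pi-r)$ almost everywhere, it suffices to consider
$r\le\pi/2$. The caps with $r\le1/\log N$ have measure $O((\log N)^{-2})$ and
may be ignored.

The remaining caps are covered by the families
\begin{equation}
\theta(y,y_0)\le\varrho/10,\qquad\varrho/2\le r\le\varrho.
\label{eq4.1}
\end{equation}
Here $\varrho=2^{-i}\pi/2\ge1/\log N$ with $i\ge0$, and for each $\varrho$
the point $y_0$ takes $O(\varrho^{-2})$ values.

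Fix one such family. Project the sphere stereographically from $-y_0$, and
dilate the plane by $1/\varrho$. A cap with $\theta(y,y_0)=\alpha$ becomes a
disc with center $x$ and radius $r'$, where
\[
|x|=\frac{\sin\alpha}{\varrho\,(\cos\alpha+\cos r)},\qquad
r'=\frac{\sin r}{\varrho\,(\cos\alpha+\cos r)} .
\]
For the caps \eqref{eq4.1} we have $(x,r')\in\Omega$. The map
$(y,r)\mapsto(x,r')$ is injective, with Jacobian $\simeq\varrho^{-3}$. Hence
$\dd\PP\lesssim\varrho^4\,\dd x\,\dd r'$.

Put $R=\varrho N^{1/2}$, and let $P$ be the image of
$\DDD_N\setminus\{-y_0\}$. The inverse of our projection is
$2\varrho$-Lipschitz, so every disc of radius $1/R$ contains $O(A)$ points of
$P$. Also $Nv(r)=R^2V(x,r')$, where
\[
V(x,r')=\frac1\pi\int_{|X-x|<r'}\frac{\dd X}{(1+\varrho^2|X|^2)^2}.
\]
This function satisfies the assumptions of Theorem~\ref{thm1.2} uniformly in
$\varrho$, and $\Lambda(y,r)=D(x,r')$.

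For large $N$ we have $R^{1/2-\varepsilon}\ge N^{1/4-\varepsilon}$ and
$\log R\gtrsim\log N$. By Theorem~\ref{thm1.2}, the caps \eqref{eq4.1} with
$|\Lambda|\le N^{1/4-\varepsilon}$ have measure
$O(\varrho^4(\log N)^{-1/80})$. Summing over $y_0$ and $\varrho$, we obtain
\eqref{eq1.4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.1} for the projective plane]
The preimage of $\DDD_N$ in $S^2$ is a set of $2N$ points of multiplicity
$O(A)$. A ball of radius $r<\pi$ in $\Rr P^2$ lifts to two disjoint antipodal
caps of radius $r/2$. Its local discrepancy equals that of either cap for the
lifted set. Under the substitution $r\mapsto r/2$, the measure $\PP$ for
$\Rr P^2$ is at most four times the measure $\PP$ for $S^2$. So the result
follows from the spherical case.
\end{proof}

\emph{Remark~4.1}. The loss $N^{\varepsilon}$ in \eqref{eq1.4} comes from the
condition $K\ge R^\varepsilon$, which absorbs the factor $\lambda^\eta$ in
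\eqref{eq2.6}. The loss in \eqref{eq2.7} costs nothing, because that estimate
is used only at the fixed scale ratio $M$. We have not tried to optimize the
exponent $1/80$.

\end{document}
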